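\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hS}{\widehat S}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cop}{cop}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

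\title{\bf FISHER--HARTWIG ASYMPTOTICS FOR WORDS AND POLYNOMIALS OF GINIBRE MATRICES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the characteristic polynomial of a word, and more generally of a non-commutative polynomial, in independent complex Ginibre matrices of size $N$. We determine its joint moments of all nonnegative real orders at points of the bulk, up to a factor $1+O(N^{-c})$. The answer has Fisher--Hartwig form, with one Barnes factor for each irreducible factor of the polynomial. For a word, the constant term is an explicit function of the lengths of its repeated subwords. We also obtain a central limit theorem for log-determinants, whose covariance counts common irreducible factors, and the universality of the smallest singular values.

The proofs use no formula for the joint law of the eigenvalues. The main step shows that a random compression of the inverse is described by a small Ginibre matrix, even after the law is tilted by an arbitrary positive power of the determinant.
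\end{abstract}

\tableofcontents

\section{Introduction}

Moments of characteristic polynomials are sensitive to the spectrum at every scale. For Haar unitary matrices they are Toeplitz determinants with Fisher--Hartwig singularities \cite{DIK}, and their asymptotics underlie the Keating--Snaith conjectures \cite{KS}. For a complex Ginibre matrix $G$ with entries of variance $1/N$, a product of Gamma functions gives
\begin{equation}\label{ginibre}
\E|\det G|^{2\gamma}=(1+O(N^{-1}))\,e^{-\gamma N}N^{\gamma^2/2}\fg(\gamma),\qquad \fg(\gamma)=\frac{(2\pi)^{\gamma/2}}{\mathsf G(1+\gamma)},
\end{equation}
where $\mathsf G$ is the Barnes function. Webb and Wong \cite{WW} treated $\det(G-z)$ for $|z|<1$. Several points were treated by Bourgade, Dubach, Hartung and Keles \cite{BDHK}, and matrices with i.i.d.\ entries by Cipolloni and Landon \cite{CL}.

Much less is known for functions of several matrices. Dubach and Peled \cite{DP} asked which combinatorial parameters of a word $w=G_{i_1}\cdots G_{i_m}$ govern the spectrum of the corresponding product $G_w$. They showed that the length governs the mixed moments, and that the coperiod $\cop(w)=\max\{k:w=u^k\}$ governs the fluctuations of polynomial statistics. The limiting eigenvalue distribution of a polynomial $P$ in Ginibre matrices was later found by Cook, Guionnet and Husson \cite{CGH} in degree two, by Han \cite{Han} in any degree, and by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} when adjoints are allowed. These results locate $\log|\det(P-z)|$ up to $o(N)$. Here we find its Laplace transform up to a factor tending to one.

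We begin with words. Call $w$ \emph{primitive} if $\cop(w)=1$, and read positions modulo $m$. A \emph{repeat of length} $\ell\ge1$ is an ordered pair $(s,t)$ of distinct positions such that $i_{s+k}=i_{t+k}$ holds for $0\le k<\ell$ and fails for $k=-1$ and $k=\ell$. Let $r_\ell(w)$ be the number of such pairs, and define the polynomials
\[
\Lambda_\ell(x,x')=\frac{x^{\ell+1}(1-x')-x'^{\,\ell+1}(1-x)}{x-x'}.
\]

\begin{theorem}\label{thm:words}
Let $w$ be a primitive word of length $m$. Let $z_1,\dots,z_p$ be distinct, with $0<|z_j|<1$, and put $x_j=|z_j|^{2/m}$. Locally uniformly in $\gamma\in[0,\infty)^p$,
\begin{multline*}
\E\prod_{j}|\det(G_w-z_j)|^{2\gamma_j}=(1+O(N^{-c}))\prod_j e^{\gamma_jNm(x_j-1)}\Big(\frac{N}{mx_j^{m-1}}\Big)^{\gamma_j^2/2}\fg(\gamma_j)\\
\times\prod_{j<l}|z_j-z_l|^{-2\gamma_j\gamma_l}\ \prod_{j,l}\prod_{\ell\ge1}\Lambda_\ell(x_j,x_l)^{-r_\ell(w)\gamma_j\gamma_l/2}.
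\end{multline*}
\end{theorem}

If $w=u^k$, then $|\det(G_w-z)|=\prod_{\zeta^k=z}|\det(G_u-\zeta)|$, so the theorem covers every word. The last product is a new feature: it separates words of equal length and coperiod, such as $G_1^2G_2$ and $G_1G_2G_3$.

Our main result concerns general polynomials without adjoints. If $P(0)\ne0$, then $\det P$ is a product of determinants of irreducible linear pencils, which we call the \emph{factors} of $P$. Each factor has a spectral radius $\varrho$, and $P$ is a \emph{bulk polynomial} if $\varrho>1$ for all its factors. If $P$ is not composite, then $P-z$ is a bulk polynomial for every $z$ in the limiting spectrum outside a real algebraic curve and a finite set (Remark \ref{rem:bulk}).

\begin{theorem}\label{thm:poly}
Let $P_1,\dots,P_q$ be bulk polynomials, let $L_1,\dots,L_p$ be their distinct factors, and let $m_{aj}$ be the multiplicity of $L_j$ in $P_a$. There are explicit numbers $\varphi(P_a)$ and an explicit quadratic form $\mathcal Q$ such that, locally uniformly in $\theta\in[0,\infty)^q$,
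\[
\E\prod_a|\det P_a(G_1,\dots,G_n)|^{2\theta_a}=(1+O(N^{-c}))\,e^{N\sum_a\theta_a\varphi(P_a)+\mathcal Q(\gamma)}\prod_jN^{\gamma_j^2/2}\fg(\gamma_j),
\]
where $\gamma_j=\sum_a\theta_am_{aj}$.
\end{theorem}

The constants are given in Theorem \ref{thm:main}. A first consequence is that the fluctuations of determinants detect common factors. This recalls Selberg's orthogonality conjecture for $L$-functions.

\begin{corollary}\label{cor:clt}
The variables $\big(\log|\det P_a|^2-N\varphi(P_a)\big)/\sqrt{\log N}$ converge jointly to a centered Gaussian vector with covariance $\sum_jm_{aj}m_{bj}$. In particular, for every word $w$ of length $m$ and $0<|z|<1$,
\[
\frac{\log|\det(G_w-z)|^2-Nm(|z|^{2/m}-1)}{\sqrt{\log N}}\xrightarrow[N\to\infty]{d}\mathcal N(0,\cop(w)).
\]
\end{corollary}

The method also identifies the smallest singular values of every bulk factor (Theorem \ref{thm:edge}). For words it gives the following extension of Edelman's law \cite{Ed}.

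\begin{corollary}\label{cor:smin}
If $w$ is primitive of length $m$ and $0<|z|<1$, then for every $t\ge0$
\[
\PP\Big(N|z|^{1/m-1}(1-|z|^{2/m})^{1/2}\,s_{\min}(G_w-z)>t\Big)\longrightarrow e^{-t^2}.
\]
\end{corollary}

Several related lines of work should be mentioned. Jury, van Rensburg and Roman \cite{JRR} proved strong Szeg\H o theorems for polynomials in Haar unitaries, which are the counterpart without singularities of the present results. Kargin \cite{Kar} studied the leading exponential rate in the free limit. Guionnet, Huang and Wang \cite{GHW} proved bulk universality for self-adjoint polynomials in Wigner matrices by means of loop equations.

We borrow four ideas. The reduction to irreducible pencils appears in \cite{HKV,Han}. Section \ref{sec:null} uses a Fock space factorization of the kind found in Lehner \cite{Le}. Section \ref{sec:flow} is an instance of the method of characteristics \cite{vSW,CES}. Sampling a few rows of the inverse is due to Tao and Vu \cite{TV}. In their setting the sampled matrix is Gaussian by the central limit theorem. In ours it has a random mean as large as its Gaussian part, and the law is tilted by a power of the determinant. We show that it is nevertheless Gaussian by combining two integrations by parts, one in the matrices and one in the sampling directions.

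We do not treat adjoints, non-Gaussian entries, factors with $\varrho\le1$, or points that merge as $N\to\infty$.

Section \ref{sec:pencils} introduces pencils and states the general formula. Section \ref{sec:flow} computes the moments of regularized determinants, and Section \ref{sec:edge} removes the regularization. The results above are derived in Section \ref{sec:appl}.

\section{Pencils of complex Ginibre matrices}\label{sec:pencils}

\subsection{Notations and conventions}

The matrices $G_1,\dots,G_n$ are independent and of size $N$, with i.i.d.\ $\mathcal N_\C(0,1/N)$ entries. Constants $C,c>0$ may change from line to line. They depend on the pencils and on an upper bound for the exponents. We take $N$ large and often omit $\otimes I_N$.

For a block matrix $Z$ with $N\times N$ blocks, $\langle Z\rangle$ is the matrix of normalized traces of its blocks. If $\psi=(\psi_\alpha)$ and $\psi'=(\psi'_\beta)$ are finite tuples of vectors of a Hilbert space, $\Gr(\psi,\psi')$ is the matrix of the inner products $(\psi_\alpha,\psi'_\beta)$, linear in $\psi$. Singular values are listed in increasing order unless stated otherwise.

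\subsection{Irreducible pencils}

A \emph{pencil} is a matrix $L=A_0\otimes I_N+\sum_{i=1}^nA_i\otimes G_i$ with $A_i\in M_d(\C)$. It is \emph{monic} if $A_0=I$. A monic pencil is \emph{irreducible} if $A_1,\dots,A_n$ are not all zero and have no nontrivial common invariant subspace. Two monic pencils are \emph{similar} if their coefficients are simultaneously conjugate. Put
\[
\Phi(B)=\sum_{i\ge1}A_iBA_i^*,\qquad \Phi^*(B)=\sum_{i\ge1}A_i^*BA_i.
\]
An irreducible monic pencil is a \emph{bulk pencil} if the spectral radius $\varrho$ of $\Phi$ exceeds $1$.

\begin{lemma}\label{lem:lin}
If $P(0)\neq0$, there are pairwise non-similar irreducible monic pencils $L_j$ and integers $m_j\ge1$ such that $\det P(G)=P(0)^N\prod_j(\det L_j)^{m_j}$ for every $N$.
\end{lemma}

\begin{proof}
Write $P=P(0)(1+Q)$. Consider the space with basis $e_v$, where $v$ runs over words of length at most $\deg P$. Let $B_i$ prepend the letter $i$, giving $0$ if the word becomes too long. Let $b^Te_v$ be the coefficient of $v$ in $Q$, and put $e=e_\emptyset$. The matrix $B=\sum B_i\otimes G_i$ is nilpotent, $b^T(1-B)^{-1}e=Q(G)$, and $b^Te=0$. Therefore
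\[
\det(1+Q(G))=\det(1-B+eb^T)=\det\big(1-(1-eb^T)B\big).
\]
Put the coefficients of this monic pencil in block triangular form with irreducible or zero diagonal blocks, and discard the zero blocks.
\end{proof}

\begin{remark}\label{rem:bulk}
Suppose that $P$ is not composite, that is, not of the form $h(Q)$ with $\deg h\ge2$. Then $P-z$ is irreducible in the free algebra for all but finitely many $z$ \cite{Vol}, and so has a single factor \cite{HKV}. If $\varrho=1$, then $\det(1-\sum A_i\otimes\overline{A_i})=0$ for the pencil constructed above. This is a polynomial equation in $1/(P(0)-z)$ and its conjugate, and it fails at $z=\infty$ by nilpotency. If $\varrho<1$, the factor is invertible at free circular variables, because in the notation of Section \ref{sec:null} it equals $(1+\sum A_i\otimes\lambda_{i*}^*)(1+\sum A_i\otimes\lambda_i)$. So $P-z$ is a bulk polynomial on the spectrum of the free limit of $P$, outside a curve and a finite set. This remark is not used in the proofs.
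\end{remark}

\subsection{Normal form and transfer operator}

We write the Hermitization of a pencil as
\[
H=\begin{pmatrix}0&L\\L^*&0\end{pmatrix}=a_0\otimes I_N+\sum_ea_e\otimes X_e,\qquad e\in\{1,\dots,n,1*,\dots,n*\},
\]
where $a_i=\left(\begin{smallmatrix}0&A_i\\0&0\end{smallmatrix}\right)$, $a_{i*}=a_i^*$, $X_i=G_i$ and $X_{i*}=G_i^*$. For two pencils $L,L'$ let $\cS(B)=\sum_ea_eBa_e'^*$. When $L=L'$ this equals $\diag(\Phi(B_{22}),\Phi^*(B_{11}))$. Put
\[
M=(a_0-i)^{-1},\qquad V=\Im M=MM^*=M^*M=\diag(V_1,V_2),
\]
so that $V_1=(1+A_0A_0^*)^{-1}$ and $V_2=(1+A_0^*A_0)^{-1}$. We call $L$ \emph{normalized} if $\cS(V)=I$, and then $\cS(M)=i$. With $E=\diag(I,-I)$ we have $Ea_e=-a_eE$ and $EM=-M^*E$.

\begin{lemma}\label{lem:normal}
Every bulk pencil $L$ has a \emph{normal form}: there are $g,h\in GL_d(\C)$ such that $gLh$ is normalized.
\end{lemma}

\begin{proof}
By irreducibility $\Phi$ preserves positive definiteness, and $(1+\Phi)^{d-1}(W)\ge c\Tr W$ for all $W\ge0$. For $W>0$ consider the scale invariant function
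\[
I(W)=\Tr\big(W\Phi(W)^{-1}\big)-\log\det\big(W\Phi(W)^{-1}\big).
\]
On a sublevel set we have $\Phi(W)\le CW$, hence $W\ge c\Tr W$. So $I$ has a minimizer $W$. After a similarity we may assume that $\Phi(W)=I$. The critical point equation then reads
\[
\Phi^*(1-W)=W^{-1}-1.
\]
Thus $Z=1-W$ is fixed by the positive, trace preserving map $\Psi(B)=W^{1/2}\Phi^*(B)W^{1/2}$. Let $\Pi$ be the projection onto the range of the positive part $Z_+$. Then
\[
\Tr Z_+=\Tr\Pi\Psi(Z)\le\Tr\Pi\Psi(Z_+)\le\Tr Z_+,
\]
so $\Psi(Z_+)$ is supported in the range of $\Pi$. This range is therefore invariant under each $W^{1/2}A_i^*$, and hence under each $A_i^*$, because $W$ commutes with $\Pi$. If $\Pi=0$, then $\Phi(W)\le W$, contradicting $\varrho>1$. Hence $W<1$. Take $g=I$ and $h=(W^{-1}-1)^{-1/2}$. The new pencil has $V_1=1-W$ and $hV_2h^*=W$, and the two equations above say that it is normalized.
\end{proof}

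For normalized pencils $L,L'$ we define
\begin{equation}\label{data}
\nu=\Tr V_1=\Tr V_2,\qquad \varphi=\log\det(1+A_0A_0^*)-\nu,\qquad \cT(B)=M\cS(B)M'^*.
\end{equation}

\begin{lemma}\label{lem:T}
If $L,L'$ are normal forms of non-similar bulk pencils, then $1$ is not an eigenvalue of $\cT$. If $L=L'$, then $\cT$ preserves the trace, and $1$ is a simple eigenvalue with eigenvector $V$.
\end{lemma}

\begin{proof}
The matrices $K_e=Ma_e$ satisfy $\sum K_e^*K_e=I$ and $\sum K_eVK_e^*=V$. Let $\cT(B)=B$ and $Z=BV'^{-1}$. Expanding the square gives
\[
\sum_e\|(K_eZ-ZK_e')V'^{1/2}\|_{HS}^2=2\Tr ZV'Z^*-2\Re\Tr\cT(B)Z^*=0.
\]
So $a_eZ=\widetilde Za_e'$ for all $e$, where $\widetilde Z=M^{-1}ZM'$. It follows that
\[
iZ=\sum a_eMa_e^*Z=\sum a_eZM'a_e'^*=\widetilde Z\sum a'_eM'a_e'^*=i\widetilde Z.
\]
Hence $a_eZ=Za_e'$ and $a_0Z=Za_0'$. Neither $(A_i)_{i\ge1}$ nor $(A_i^*)_{i\ge1}$ has a common kernel, so the off-diagonal blocks of $Z$ vanish. Moreover $A_iZ_{22}=Z_{11}A_i'$ for $0\le i\le n$. By Schur's lemma, $Z=0$ in the first case and $Z$ is scalar in the second. In the second case $\cT$ is positive and trace preserving, hence power bounded, so the eigenvalue $1$ has no Jordan block.
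\end{proof}

The next lemma solves the matrix Dyson equation near the origin.

\begin{lemma}\label{lem:dyson}
Let $L$ be as above. For $0\le\eta\le\eta_0$ there is a smooth family of positive block diagonal matrices $\Theta(\eta)$ with $\Theta(0)=I$ such that $M(\eta)=(a_0-i\Theta)^{-1}$ and $V(\eta)=\Im M(\eta)$ satisfy $\Theta=\eta+\cS(V)$. Let $\cT(\eta)$ be defined by \eqref{data} with $M(\eta)$, and let
\[
\varphi(\eta)=\log|\det(a_0-i\Theta)|-\tfrac12\Tr V\cS(V).
\]
Then $\varphi(\eta)=\varphi+2\nu\eta+O(\eta^2)$. For $L=L'$ we have $\det(1-\cT(\eta))=\eta\det{}'(1-\cT)(1+O(\eta))$, where $\det'$ omits the zero eigenvalue.
\end{lemma}

\begin{proof}
For every positive block diagonal $\Theta$, the matrix $V=\Im(a_0-i\Theta)^{-1}$ is block diagonal, and
\begin{equation}\label{chiral}
\Tr EV\big(\Theta-\cS(V)\big)=0.
\end{equation}
Indeed the two blocks of $V\Theta$ have the same spectrum, and $\Tr V_1\Phi(V_2)=\Tr V_2\Phi^*(V_1)$. Consider the system $\Theta-\cS(V)=\eta+\zeta E$, $\Tr EV=0$ in the unknowns $(\Theta,\zeta)$. By \eqref{chiral}, any solution has $\zeta=0$.

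Let $(\dot\Theta,\dot\zeta)$ lie in the kernel of the linearized system at $(I,0)$. Then $\dot\zeta=0$ by \eqref{chiral}, and $\dot\Theta=\cS(M\dot\Theta M)$. So $M\dot\Theta ME$ is fixed by $\cT$, and Lemma \ref{lem:T} shows that $\dot\Theta$ is a multiple of $E$. The derivative of $\Tr EV$ in the direction $E$ is $-2\nu\ne0$, so $\dot\Theta=0$. The implicit function theorem now applies.

Differentiation gives $\varphi'(\eta)=\Tr V(\eta)$. Finally $\cT(\eta)V(\eta)=V(\eta)-\eta M(\eta)M(\eta)^*$. Applying the left eigenvector, which is $\Tr+O(\eta)$, shows that the eigenvalue near $1$ equals $1-\eta+O(\eta^2)$.
\end{proof}

We can now give the precise form of Theorem \ref{thm:poly}. From here on, $L_1,\dots,L_p$ are normal forms of pairwise non-similar bulk pencils, and $\cT_{jl}$ is the operator \eqref{data} for the pair $(L_j,L_l)$.

\begin{theorem}\label{thm:main}
Locally uniformly in $\gamma\in[0,\infty)^p$,
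\[
\E\prod_j|\det L_j|^{2\gamma_j}=(1+O(N^{-c}))\prod_je^{N\gamma_j\varphi_j}\Big(\frac{2N\nu_j}{|\det{}'(1-\cT_{jj})|}\Big)^{\gamma_j^2/2}\fg(\gamma_j)\prod_{j<l}|\det(1-\cT_{jl})|^{-\gamma_j\gamma_l}.
\]
\end{theorem}

\paragraph{Example.} The pencil $L=G_1$ is normalized, with $\nu=1$ and $\varphi=-1$. The eigenvalues of $\cT$ are $1,-1,0,0$, so the formula reduces to \eqref{ginibre}. This pencil has no monic form. However, Lemma \ref{lem:dyson} and Section \ref{sec:flow} apply to it, since they use only the normalization and the conclusion of Lemma \ref{lem:T}.

\subsection{Almost null vectors}\label{sec:null}

A \emph{left} or \emph{right} vector of $L$ is a vector of $\C^{d}\otimes\C^N$, placed in the first or the second half of $\C^{2d}\otimes\C^N$ respectively. Put $\|\psi\|_H=\|\psi\|+N^{1/6}\|H\psi\|$. Thus $\|H\psi\|$ is $\|L^*\psi\|$ for a left vector and $\|L\psi\|$ for a right vector.

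\begin{proposition}\label{prop:null}
With probability at least $1-\exp(-N^{1/4})$, all left or right vectors $\psi$ of $L_j$ and $\psi'$ of $L_l$ satisfy
\[
\big\|\Gr(\psi,\psi')-(\psi,\psi')\,Q\big\|\le CN^{-1/12}\|\psi\|_H\|\psi'\|_{H'}.
\]
Here $Q=V_1/\nu$ for two left vectors of the same pencil, and $Q=V_2/\nu$ for two right vectors of the same pencil. In all other cases the term $(\psi,\psi')Q$ is absent.
\end{proposition}

\begin{proof}
We first replace $X_e$ by $\lambda_e+\lambda_{e*}^*$, where the $\lambda_e$ are creation operators on the full Fock space, $\lambda_e^*\lambda_f=\delta_{ef}$. The $G_i$ become free circular variables. The operator $T=-\sum Ma_e\otimes\lambda_e$ is an isometry, since $T^*T=\cS(V)=I$. Using $\cS(M^*)=-i$, we obtain
\[
H=(1-T^*)\Big(a_0+i+\sum_ea_e\otimes\lambda_e\Big).
\]
Let $k=(a_0+i+\sum a_e\otimes\lambda_e)\psi$. The component of $k$ in the half containing $\psi$ is $i\psi$, and
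\[
\|k-Tk\|^2=2\Re\,((1-T^*)k,k)\le C\|H\psi\|\|\psi\|.
\]
Define $k'$ likewise. Since $\Gr(Tk,T'k')=\cT\Gr(k,k')$, Lemma \ref{lem:T} shows that $\Gr(k,k')$ is close to $0$ if $j\ne l$, and close to $\C V$ if $j=l$. The distance is at most $C\|k-Tk\|\|k'\|+C\|k\|\|k'-T'k'\|$. We extract the block that contains $\Gr(\psi,\psi')$, and identify the multiple of $V_1$ or $V_2$ by taking the trace. For every $\delta\in(0,1]$ this gives
\[
\big\|\Gr(\psi,\psi')-(\psi,\psi')Q\big\|\le C\delta\big(\|\psi\|^2+\|\psi'\|^2\big)+C\delta^{-3}\big(\|H\psi\|^2+\|H'\psi'\|^2\big).
\]
For the real part of a given entry, this inequality says that $Z\ge0$, where $Z$ is a self-adjoint polynomial of degree two in the circular variables, with matrix coefficients and $\|Z\|\le C\delta^{-3}$.

We return to matrices by \cite[Theorem 1.1]{CGV}, which states the following. Let $Y$ be a polynomial with matrix coefficients of dimension at most $e^{cN\epsilon^2}$, where $0<\epsilon\le1$. Its norm at independent GUE matrices is at least $1+\epsilon$ times its norm at free semicircular variables with probability at most $(N/c\epsilon)e^{-cN\epsilon^2}$. The constant $c$ depends only on the degree and the number of variables.

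Write each $G_i$ in terms of two GUE matrices, and take $Y=\|Z\|-Z$, $\epsilon=N^{-1/3}$ and $\delta=N^{-1/12}$. We obtain $Z(G)\ge-CN^{-1/12}$. The claim follows by rescaling $\psi$ and $\psi'$ by complex numbers.
\end{proof}

\section{Regularized determinants}\label{sec:flow}

Let $F_j(\eta)=\log\det(L_j^*L_j+\eta^2)$. In this section $\delta>0$ is fixed and $K=N\eta$ lies in $[N^\delta,\eta_0N]$.

\begin{proposition}\label{prop:flow}
There are terminal values $\fm_j$ of continuous martingales started at $0$, with brackets bounded by $C\log N$, for which the following holds. If $1\le u\le K/\log^3N$, then with probability at least $1-Ce^{-cu^2}\log N$,
\begin{align}
\|\langle(H_j-i\eta)^{-1}\rangle-M_j(\eta)\|&\le Cu(\log N)/K,\label{local}\\
|F_j(\eta)-N\varphi_j(\eta)-\fm_j|&\le Cu^2(\log N)^2/K,\label{drift}\\
\big|[\fm_j,\fm_l]+\log|\det(1-\cT_{jl}(\eta))|\big|&\le Cu(\log N)^2/K.\label{bracket}
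\end{align}
\end{proposition}

\begin{proof}
Replace each $G_i$ by a matrix Brownian motion that starts at $0$ and equals $G_i$ at time $s=1$. In this proof $M,V,\Theta$ are evaluated at $\eta$, and $\Sigma=\cS(V)=\Theta-\eta$. Choose $c_0>0$ with $c_0\Sigma\le1$ for all pencils, and put
\[
t=1-s+c_0\eta,\qquad h_s=\eta+(1-s)\Sigma\ge t\Sigma,\qquad R=(H_s-ih_s)^{-1},\qquad \Delta=\langle R\rangle-M.
\]
At $s=0$ we have $R=M$. For two pencils, possibly equal, let $\cY(B)=\langle RBR'\rangle$. It\^o's formula and the identity $\cS(M)=i\Sigma$ give
\begin{align}
d\log|\det(H_s-ih_s)|&=\Tr(R\,dH)-\tfrac N2\big(\Tr V\cS(V)+\Tr\Delta\cS(\Delta)\big)ds,\label{ito1}\\
d\Delta&=-\langle R\,dH\,R\rangle+\langle R\cS(\Delta)R\rangle ds,\label{ito2}\\
d\cY(B)&=\cY\cS\cY(B)\,ds+\langle R\cS(\Delta)RBR'+RBR'\cS(\Delta')R'\rangle ds+d(\text{martingale}).\label{ito3}
\end{align}
The real martingales $\int\Tr(R\,dH)$ have bracket $\int\Tr(\cY\cS)\,ds$, where the trace is that of an operator on matrices.

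We use the norms $\|B\|_V=\|V^{-1/2}BV'^{-1/2}\|$ and $\|B\|_\Sigma=\|\Sigma^{-1/2}B\Sigma'^{-1/2}\|$. Both are equivalent to the operator norm, and $\|\cS(B)\|_\Sigma\le\|B\|_V$ by Cauchy--Schwarz. Stop all processes when $\|\Delta\|_V$ reaches $1/\log N$ for some pencil, and let $\fm_j$ be the stopped martingale of \eqref{ito1}. Before this time, Cauchy--Schwarz and the identities $Rh_sR^*=R^*h_sR=\Im R$ give
\begin{equation}\label{ward}
\|\cY(B)\|_V\le\frac{1+1/\log N}{t}\|B\|_\Sigma,\qquad \|R\|\le\frac Ct,\qquad \frac1N\Tr RR^*\le\frac Ct.
\end{equation}
In particular $[\fm_j,\fm_j]\le C\log N$. The martingales in \eqref{ito2} and \eqref{ito3} have bracket densities at most $CN^{-2}t^{-3}$ and $CN^{-2}t^{-5}$. Apply the exponential martingale inequality on dyadic ranges of $t$. With the stated probability, these two martingales are bounded at all times by $u/(Nt)$ and $u/(Nt^2)$.

On this event, \eqref{ito2} and \eqref{ward} yield
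\[
\|\Delta_s\|_V\le\frac u{Nt_s}+\int_0^s\frac{1+1/\log N}{t_r}\|\Delta_r\|_V\,dr.
\]
The Gronwall factor between times $r$ and $s$ is at most $Ct_r/t_s$, so $\|\Delta\|_V\le Cu(\log N)/(Nt)$. This is less than $1/\log N$, so the processes are never stopped. We get \eqref{local}, and \eqref{drift} follows by integrating \eqref{ito1}.

Next let $\mathcal M(B)=MBM'$ and $\cY^0=(1-s\mathcal M\cS)^{-1}\mathcal M$. This solves $d\cY^0=\cY^0\cS\cY^0ds$ with the same initial value as $\cY$. Since $M\Theta M^*=M^*\Theta M=V$ and $\Theta\ge(1+c_0\eta)\Sigma$, we have $\|\cY^0(B)\|_V\le\|B\|_\Sigma/t$. Write
\[
\cY\cS\cY-\cY^0\cS\cY^0=(\cY-\cY^0)\cS\cY+\cY^0\cS(\cY-\cY^0).
\]
The middle term of \eqref{ito3} is $O(u(\log N)/(Nt^3))$, and the Gronwall factor is now $C(t_r/t_s)^2$. Hence $\|\cY-\cY^0\|\le Cu(\log N)^2/(Nt^2)$. Finally $\int_0^1\Tr(\cY^0\cS)\,ds=-\log\det(1-\mathcal M\cS)$, and $\mathcal M\cS$ is conjugate to $\cT(\eta)$ through $B\mapsto BE$. Taking real parts proves \eqref{bracket}.
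\end{proof}

\begin{corollary}\label{cor:count}
Let $K\le N^{1/2}$. With probability at least $1-\exp(-K^{3/2})$, the singular values of each $L_j$ satisfy $s_k\ge ck/N$ for $k\ge CK$, and $s_k\le Ck/N$ for $CK\le k\le cN$.
\end{corollary}

\begin{proof}
Apply \eqref{local}, with the largest allowed $u$, at all dyadic $\eta\in[K/N,\eta_0]$. This gives $cN\le\sum_k\eta/(s_k^2+\eta^2)\le CN$. The upper bound shows that at most $CN\eta$ singular values lie below $\eta$. Consequently those above $A\eta$ contribute at most $CN/A$ to the sum. For $A$ large, at least $cN\eta$ singular values therefore lie below $A\eta$.
\end{proof}

\begin{proposition}\label{prop:reg}
For each $q\ge0$,
\begin{equation}\label{apriori}
\E\,e^{q(F_j(\eta)-N\varphi_j)}\le e^{C_qK}.
\end{equation}
If moreover $\eta\le N^{-2/3}$, then with $\kappa_j=\nu_jK$,
\begin{multline}\label{regmom}
\E\,e^{\sum_j\gamma_j(F_j(\eta)-N\varphi_j)}\\=(1+O(N^{-c}))\prod_je^{2\gamma_j\kappa_j}\big(\eta|\det{}'(1-\cT_{jj})|\big)^{-\gamma_j^2/2}\prod_{j<l}|\det(1-\cT_{jl})|^{-\gamma_j\gamma_l}.
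\end{multline}
\end{proposition}

\begin{proof}
For $K\le x\le\eta_0N$ we have $F_j(\eta)\le F_j(x/N)$ and $N\varphi_j(x/N)\le N\varphi_j+Cx$. Apply Proposition \ref{prop:flow} at $x/N$ with $u=x^{2/3}$, together with $\PP(\fm_j>x)\le e^{-cx^2/\log N}$. This gives
\[
\PP(F_j(\eta)-N\varphi_j>Cx)\le e^{-cx^{4/3}}.
\]
Larger deviations are handled by Cauchy--Schwarz and the crude bound $\E e^{2qF_j(\eta)}\le e^{C_qN}$. This proves \eqref{apriori}.

Let $Y=\sum\gamma_j(F_j(\eta)-N\varphi_j(\eta))$ and $\fm=\sum\gamma_j\fm_j$. Take first $u=K^{2/3}$. On the event of Proposition \ref{prop:flow} we have $Y\le\fm+CK^{1/3}\log^2N$. Its complement contributes at most $\exp(CK-cK^{4/3})$ to $\E e^{2Y}$, by \eqref{apriori}. Hence $\E e^{2Y}\le\exp(K^{2/5})$.

Now take $u=K^{1/4}$. The complement of the event contributes at most $\exp(K^{2/5}-cK^{1/2})$ to $\E e^Y$. On the event,
\[
e^Y=(1+O(K^{-1/3}))\,e^{\fm-[\fm,\fm]/2}\prod_{j,l}|\det(1-\cT_{jl}(\eta))|^{-\gamma_j\gamma_l/2}.
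\]
The exponential martingale has mean $1$ and second moment at most $N^C$. Lemmas \ref{lem:T} and \ref{lem:dyson} now give \eqref{regmom}.
\end{proof}

\section{The hard edge}\label{sec:edge}

We compare $\det L_j$ with its regularization. Fix a small $\varepsilon>0$, and let
\[
K=N^\varepsilon,\qquad \eta=K/N,\qquad J=\lfloor K^{12}\rfloor.
\]
Exponents in bounds of the form $J^C$ never depend on $\varepsilon$, which is chosen last. We usually drop the index of the pencil.

\subsection{Sampling the inverse}

Let $y_0$ be an $N\times J$ matrix of i.i.d.\ $\mathcal N_\C(0,1/N)$ entries, independent of the $G_i$. Put $y=I_d\otimes y_0$, $D=dJ$ and $R=L^{-1}$. Choose a $D\times D$ matrix $S$ with $S^*S=(y^*RR^*y)^{-1}$, and set $U^*=Sy^*R$. Then
\begin{equation}\label{US}
U^*U=I,\qquad U^*L=Sy^*.
\end{equation}
The pair $(U,S)$ is unique up to $(UO^*,OS)$ with $O$ unitary. After a unitary change of basis we may assume that $V_2$ is diagonal. Define
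\[
\hS=\sqrt{N\nu}\,S\,(V_2^{1/2}\otimes I_J),\qquad \cD=\prod_j\Big(e^{-N\varphi_j}\frac{|\det L_j|^2}{|\det\hS_j|^2}\Big)^{\gamma_j}.
\]

These objects have two descriptions. First, let $A$ be the restriction of $L$ to the orthogonal complement of the range of $y$. The columns of $U$ span the orthogonal complement of the range of $A$, and
\[
|\det L|^2=\det(A^*A)\det(y^*y)|\det S|^2.
\]
So \emph{$\cD$ and a choice of $U$ are determined by $y_0$ and the restrictions of the $G_i$ to the orthogonal complement of its range.}

Second, let $R=\sum_kv_ku_k^*/s_k$ be the singular value decomposition. Then
\begin{equation}\label{xi}
(\hS^*\hS)^{-1}=\sum_k\sigma_k^{-2}\xi_k\xi_k^*,\qquad \sigma_k=N\nu s_k,\quad \xi_k=\sqrt{N\nu}\,(V_2^{-1/2}\otimes I_J)\,y^*v_k\in\C^D.
\end{equation}
Given $G$, the $\xi_k$ form a Gaussian family whose covariance operator is at most $C$. Let $\Xi_k=(\xi_1,\dots,\xi_k)$. On the event of Proposition \ref{prop:null}, and if $s_k\le N^{-1/6}$, the covariance of $\Xi_k$ is $I+O(kN^{-1/12})$. We use the standard fact that the singular values of an $a\times b$ standard Gaussian matrix, $a\ge b$, lie within $\sqrt b+x$ of $\sqrt a$ with probability at least $1-2e^{-cx^2}$.

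\begin{lemma}\label{lem:convert}
We have $\E\cD^q\le e^{C_qJ}$. Moreover $f_*(\hS)=\prod_j\det(\hS_j^*\hS_j+\kappa_j^2/D_j)^{\gamma_j}$ satisfies
\[
\E[\cD f_*(\hS)]=(1+O(K^{-1}))\,\E\,e^{\sum_j\gamma_j(F_j(\eta)-N\varphi_j)}.
\]
\end{lemma}

\begin{proof}
Let $Z=(\hS^*\hS)^{-1}$, and let $\E_y$ be the expectation given $G$. For $t>0$ and $q\ge1$ we claim that
\begin{equation}\label{hyper}
\E_y\det(1+tZ)^q\le\prod_k(1+C_qtD\sigma_k^{-2})^q.
\end{equation}
Indeed $\det(1+tZ)=\sum_bt^b\|\Lambda^b(\Xi\sigma^{-1})\|_{HS}^2$, where $\Xi\sigma^{-1}$ has columns $\xi_k/\sigma_k$. The exterior power $\Lambda^b(\Xi\sigma^{-1})$ lies in the $b$-th Gaussian chaos. Its second moment increases with the covariance of $\Xi$, so it is at most $(CD)^b$ times the $b$-th elementary symmetric function of the $\sigma_k^{-2}$. Hypercontractivity gives \eqref{hyper}. Since $\det Z\le\det(1+Z)$, the first claim follows from \eqref{hyper}, \eqref{apriori} and H\"older's inequality.

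For the second claim, note that $\cD f_*=\prod_j(e^{F_j(\eta)-N\varphi_j}\rho_j)^{\gamma_j}$, where
\[
\rho=\frac{\det(1+\kappa^2Z/D)}{\prod_k(1+\kappa^2\sigma_k^{-2})}.
\]
By \eqref{hyper} and \eqref{apriori}, we may discard the complement of the events of Proposition \ref{prop:null} and Corollary \ref{cor:count}, at a cost $\exp(CK-cK^{3/2})$. On these events let $b=\lfloor K^3\rfloor$, and let $\lambda_\pm$ be the extreme eigenvalues of $\Xi_b^*\Xi_b/D$. Splitting \eqref{xi} at $k=b$ gives
\[
b\log\min(1,\lambda_-)-C/K\le\log\rho\le b\log\max(1,\lambda_+)+\frac{\kappa^2}D\sum_{k>b}\frac{\|\xi_k\|^2}{\sigma_k^2}.
\]
The last term is a nonnegative Gaussian quadratic form with mean $O(1/K)$. Also $b|\lambda_\pm^{1/2}-1|$ exceeds $CK^{-3/2}+xK^{-3}$ with probability at most $2e^{-cx^2}$. Hence $\E_y\rho^q\le1+C_q/K$ for each $q$, and $\rho\ge1-C/K$ with probability $1-O(1/K)$. It follows that $\E_y\prod\rho_j^{\gamma_j}=1+O(1/K)$.
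\end{proof}

\subsection{The sampled matrix is Gaussian}

Let $\Gamma=(\Gamma_j)$ be independent $D_j\times D_j$ matrices with i.i.d.\ standard complex Gaussian entries.

\begin{proposition}\label{prop:stein}
Fix $C_0$, and let $\varepsilon$ be small enough. Let $f(\hS_1,\dots,\hS_p)$ be smooth and invariant under left multiplication of each argument by a unitary matrix. Assume that
\[
J^{-C_0J}\le f\le(J+\|\hS\|)^{C_0J},\qquad \|\nabla f\|+\|\nabla^2f\|\le J^{C_0}f.
\]
Then $\E[\cD f(\hS)]=(1+O(N^{-1/200}))\,\E\cD\cdot\E f(\Gamma)$.
\end{proposition}

\begin{proof}
For each entry $x$ of each $\hS_j$, let $v_x\ge c$ be the diagonal entry of $V_2\otimes I_J$ attached to its column. Consider the Ornstein--Uhlenbeck generator
\[
\mathcal L=\sum_xv_x\big(\partial_x\bar\partial_x-\tfrac12x\partial_x-\tfrac12\bar x\bar\partial_x\big),
\]
whose stationary law is that of $\Gamma$. By Mehler's formula, $\Psi=e^{\tau\mathcal L}f$ has the same invariance as $f$, and
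\begin{equation}\label{Psi}
J^{-C_0J}\le\Psi\le(J+\|\hS\|)^{CJ},\qquad \|\nabla\Psi\|+\|\nabla^2\Psi\|\le e^{-c\tau}J^{C_0}\Psi.
\end{equation}
Put $\mathcal Z(\tau)=\E[\cD\Psi(\hS)]$. Then $\mathcal Z(\infty)=\E\cD\cdot\E f(\Gamma)$, so it suffices to prove that
\begin{equation}\label{goal}
|\mathcal Z'(\tau)|=|\E[\cD\,\mathcal L\Psi]|\le e^{-c\tau}J^CN^{-1/100}\mathcal Z(\tau).
\end{equation}

\emph{Step 1: the typical event.} Let $\cG$ be the event, depending only on $G$, on which the following hold: $\|G_i\|\le3$; the conclusion of Proposition \ref{prop:null}; the bounds of Corollary \ref{cor:count} for $k\ge J/3$; and \eqref{local} at $\eta_*=N^{-99/100}$ with $u=J$. Let
\[
b=\lfloor D/2\rfloor,\qquad R_{\rm far}=\sum_{k>b}v_ku_k^*/s_k,\qquad \beta=1+\max_js_{\min}(\Xi_{b})^{-1}.
\]
Let $\cA$ be the event that, for all pencils,
\[
\|y^*y-1\|\le N^{-1/3},\qquad \|\hS\|\le J^2,\qquad \|y^*R_{\rm far}\|\le J^2\sqrt N.
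\]
The event $\cG\cap\cA$ fails with probability at most $\exp(-J^{5/4})$. For the second condition, keep only the first $J^3$ terms of \eqref{xi}. For the third, use $\E_y\|y^*R_{\rm far}\|_{HS}^2\le CN$ and Gaussian concentration.

On $\cG$, the squared distance from a column of $\Xi_b$ to the span of the others stochastically dominates half a Gamma variable of parameter $D-b+1$. The negative second moment identity therefore gives $\E_y\beta^{J/2}\le J^{CJ}$.

By \eqref{US}, $\|S\|\le\|L\|\|y\|\|(y^*y)^{-1}\|$ always holds. So, by Lemma \ref{lem:convert} and H\"older's inequality, the complement of $\cG\cap\cA$ contributes at most $e^{-c\tau}N^{CJ}\exp(-cJ^{5/4})$ to each expectation in Step 3. The same estimate for $f_*$, combined with Lemma \ref{lem:convert} and \eqref{regmom}, shows that $\E\cD\ge J^{-CJ}$. Hence $\mathcal Z\ge J^{-CJ}$, and these contributions are negligible in \eqref{goal}.

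On $\cG\cap\cA$, the density $\cD\Psi/\mathcal Z$ has $L^2$ norm at most $J^{CJ}$. It thus integrates $\beta^{J/4}$ to at most $J^{CJ}$. By Jensen's inequality, for every fixed $q$,
\begin{equation}\label{beta}
\E[\beta^q\cD\Psi;\,\cG\cap\cA]\le J^{C_q}\mathcal Z.
\end{equation}

\emph{Step 2: estimates on $\cG\cap\cA$.} Put
\[
X=RUS,\qquad R_\perp=R(1-UU^*)=(1-Xy^*)R.
\]
Then $y^*X=I$, $LX=US$ and $y^*R_\perp=0$. Every right vector $x$ satisfies
\begin{equation}\label{xbound}
\|x\|\le\beta J^C\big(N\|Lx\|+\sqrt N\|y^*x\|\big).
\end{equation}
Indeed $x_{\rm far}=R_{\rm far}Lx$ has norm at most $CN\|Lx\|$. The remainder lies in the span of $v_1,\dots,v_b$, where $y^*$ is bounded below by $c/(\beta\sqrt N)$, and its image under $y^*$ is $y^*x-y^*R_{\rm far}Lx$. Consequently
\[
\|X\|\le\beta J^C\sqrt N,\qquad \|R_\perp\|\le\beta J^CN,\qquad \|LX\|+\|L^*U\|\le J^C/\sqrt N.
\]
Off $\cA$, the same argument bounds $X$ and $R_\perp$ on $\cG$ by powers of $N$, $\beta$, $\|y\|$ and $\|(y^*y)^{-1}\|$. This is what Step 1 requires.

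By Proposition \ref{prop:null}, if $u$ is a column of $U_j$ and $x$ is a column of $X_l$, then
\begin{equation}\label{UX}
\|\Gr(x,u)\|\le\beta J^CN^{1/2-1/12}.
\end{equation}
We also claim that
\begin{equation}\label{Rperp}
\|\langle R_\perp\rangle-A_0^*V_1\|\le(\beta J)^CN^{-1/100}.
\end{equation}
The matrix $R_*=L^*(LL^*+\eta_*^2)^{-1}$ is the lower left block of $(H-i\eta_*)^{-1}$, and $A_0^*V_1$ is the same block of $M$. So \eqref{Rperp} holds for $R_*$, by \eqref{local}.

Write $Z=R_\perp-R_*=\sum_k\zeta_kx_kx_k'^*$, with singular values $\zeta_k$ in decreasing order. The singular values of $R-R_*$ are at most $\eta_*^2/s_k^3$, and $R-R_\perp$ has rank $D$. Together with the bound on $\|R_\perp\|$, this gives $\zeta_k\le\beta J^CN^{1.02}k^{-3}$ for all $k$. The terms with $\zeta_k\le N^{2/3}$ therefore contribute at most $\beta J^CN^{-1/5}$ to $\langle Z\rangle$.

For the other terms we use $\|LZ\|\le2$ and $\|ZL\|\le\beta J^C\sqrt N$. These bounds give $\|x_k\|_H\le C$ for the right vector $x_k$, and $\|x'_k\|_H\le\beta J^C$ for the left vector $x_k'$. By Proposition \ref{prop:null}, these terms contribute at most $(\beta J)^CN^{0.02-1/12}$. This proves \eqref{Rperp}.

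\emph{Step 3: two integrations by parts.} By \eqref{US},
\begin{equation}\label{split}
S\,y^*y=g+U^*y\,(A_0\otimes I_J),\qquad g=\sum_iU^*(A_i\otimes G_iy_0).
\end{equation}
For a $D\times D$ matrix $B$ write $B\cdot\partial\Psi=\sum B_{ab}\,\partial\Psi/\partial S_{ab}$. We pair \eqref{split} with $\partial\Psi$, multiply by $\cD$ and take expectations. The symbol $\approx$ means equality up to the right-hand side of \eqref{goal}. On the left-hand side, $y^*y$ may be replaced by $1$ with this accuracy.

For the term $g$, condition on $y_0$ and on the restrictions of the $G_i$ to the orthogonal complement of its range. Then $\cD$ and the $U_j$ are fixed, and the $g_j$ are jointly centered circular Gaussian. Apply Proposition \ref{prop:null} to the columns of the $U_j$, and use $\Phi^*(V_1)=I$. On $\cG\cap\cA$, the joint covariance of the matrices $\sqrt{N\nu_j}\,g_j$ is then $I+O(J^CN^{-1/12})$. Gaussian integration by parts and \eqref{Psi} give
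\begin{equation}\label{ibp1}
\E[\cD\,g\cdot\partial\Psi]\approx\frac1{N\nu}\E\Big[\cD\sum_{a,b}\frac{\partial^2\Psi}{\partial S_{ab}\partial\overline{S_{ab}}}\Big]=\E\Big[\cD\sum_{x}v_x\partial_x\bar\partial_x\Psi\Big],
\end{equation}
where $x$ runs over the entries of the matrix $\hS$ under consideration.

For the other term, condition on $G\in\cG$, and integrate by parts in the explicit factor $y$. This replaces each entry of $y_0$ by $N^{-1}$ times the derivative in its conjugate. The integrand does not depend on the choice of $(U,S)$, so we may let this pair vary in any way consistent with its definition. Differentiating $S^*S=(y^*RR^*y)^{-1}$ and $U^*=Sy^*R$ shows that one such way is
\[
\delta S=-S\,\delta y^*X,\qquad \delta U^*=S\,\delta y^*R_\perp.
\]
The part of $\delta\log\cD$ that is linear in $\delta y^*$ is $\sum_l\gamma_l\Tr(\delta y^*X_l)$.

When the derivative falls on $U^*$, the factor $U^*y$ is replaced by $S(\langle R_\perp\rangle\otimes I_J)$. When it falls on $\cD$ or on $\partial\Psi$, the summation over the row index of $y_0$ produces an entry of $N^{-1}\Gr(x,u)$, with $x,u$ as in \eqref{UX}. Since $\partial/\partial S=\sqrt{N\nu v_x}\,\partial_x$, the total of the latter terms on $\cG\cap\cA$ is at most $e^{-c\tau}\beta J^CN^{-1/12}\cD\Psi$. Now use \eqref{Rperp}, \eqref{beta} and $A_0^*V_1A_0=1-V_2$. We obtain
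\begin{equation}\label{ibp2}
\E\big[\cD\,\big(U^*y(A_0\otimes I_J)\big)\cdot\partial\Psi\big]\approx\E\big[\cD\,\big(S((1-V_2)\otimes I_J)\big)\cdot\partial\Psi\big].
\end{equation}

Equations \eqref{split}, \eqref{ibp1} and \eqref{ibp2} together give
\[
\E\Big[\cD\sum_xv_x\,x\,\partial_x\Psi\Big]\approx\E\Big[\cD\sum_xv_x\partial_x\bar\partial_x\Psi\Big].
\]
Taking real parts and summing over the pencils proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f_t=\prod_j\det(\hS_j^*\hS_j+t^2)^{\gamma_j}$, so that $\cD f_0=\prod_j(e^{-N\varphi_j}|\det L_j|^2)^{\gamma_j}$. We first extend Proposition \ref{prop:stein} to the singular function $f_0$. Put
\[
\chi=J^{-1}+\sum_jt^2\Tr(\hS_j^*\hS_j+t^2)^{-1},\qquad\text{so that}\qquad 0\le f_t-f_0\le C\chi f_t.
\]
The determinant of $\Gamma_j^*\Gamma_j$ is any of its principal minors times independent Gamma variables of mean at least $1$. Expanding in principal minors therefore gives, for $q\ge1$,
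\[
\|\det(\Gamma_j^*\Gamma_j+t^2)\|_q\le(1+t^2)^{D_j}\|\det\Gamma_j^*\Gamma_j\|_q.
\]
By \eqref{ginibre}, it follows that $\|f_t(\Gamma)\|_2\le J^C\E f_0(\Gamma)$ whenever $t\le1/J$. Also $\|\chi(\Gamma)-J^{-1}\|_2\le J^Ct$, because $\PP(s_{\min}(\Gamma_j)\le x)\le D_jx^2$. So for $t=J^{-C_1}$ with $C_1$ large,
\[
\E[\chi f_t(\Gamma)]\le CJ^{-1}\E f_0(\Gamma).
\]
The functions $f_t$, $\chi f_t$ and $f_*$ satisfy the hypotheses of Proposition \ref{prop:stein} for some $C_0$, and we now fix $\varepsilon$. Applying the proposition to $f_t$ and $\chi f_t$ yields
\[
\E[\cD f_0]=(1+O(N^{-c}))\,\E\cD\cdot\E f_0(\Gamma).
\]
Applying it to $f_*$ and dividing, we eliminate $\E\cD$. By Lemma \ref{lem:convert},
\[
\frac{\E\prod_j|\det L_j|^{2\gamma_j}}{\E\,e^{\sum\gamma_jF_j(\eta)}}=(1+O(N^{-c}))\prod_j\frac{\E|\det\Gamma_j|^{2\gamma_j}}{\E\det(\Gamma_j^*\Gamma_j+\kappa_j^2/D_j)^{\gamma_j}}.
\]
Each quotient on the right concerns one Ginibre matrix $\Gamma_j/\sqrt{D_j}$, regularized at $\kappa_j/D_j$. By \eqref{ginibre}, and by \eqref{regmom} for the pencil $G_1$ in size $D_j$, it equals
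\[
(1+O(N^{-c}))\,e^{-2\gamma_j\kappa_j}(2\kappa_j)^{\gamma_j^2/2}\fg(\gamma_j).
\]
Multiplying by \eqref{regmom} and using $\kappa_j/\eta=N\nu_j$ completes the proof.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Determinants of polynomials}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
A normal form with constant coefficient $A_0$ has determinant $(\det A_0)^N$ times that of the monic pencil. Lemma \ref{lem:lin} and Theorem \ref{thm:main} therefore give the result, with
\[
\varphi(P_a)=\log|P_a(0)|^2+\sum_jm_{aj}\big(\varphi_j-\log|\det A_0^{(j)}|^2\big)
\]
and with $\mathcal Q$ read off from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:clt}]
Let $Y_j=(\log|\det L_j|^2-N\varphi_j)/\sqrt{\log N}$. Theorem \ref{thm:main} with $\gamma_j=u_j/\sqrt{\log N}$ gives $\E e^{u\cdot Y}\to e^{|u|^2/2}$ for $u\in[0,\infty)^p$. The laws tilted by $e^{\sum Y_j}$ then have Laplace transforms that converge near the origin, so they converge weakly. Undoing the tilt, $Y$ converges vaguely, and hence weakly, to a standard Gaussian vector. The first claim follows.

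For $w=u^k$ with $u$ primitive, the polynomial $w-z$ has $k$ distinct factors, one for each $k$-th root of $z$. These factors and their constants are computed in the next subsection.
\end{proof}

\subsection{Characteristic polynomials of words}

\begin{proof}[Proof of Theorem \ref{thm:words}]
Let $\mathbb G=\sum_{s\in\mathbb Z/m}E_{s,s+1}\otimes G_{i_s}=\sum_iB_i\otimes G_i$, where the $E_{s,t}$ are matrix units. If $\omega^m=z$, then $|\det(\mathbb G-\omega)|=|\det(G_w-z)|$. Since $w$ is primitive, $B_{i_s}\cdots B_{i_{s+m-1}}=E_{ss}$. Hence the $B_i$ generate $M_m(\C)$, and $1-\mathbb G/\omega$ is irreducible, with $\varrho=|\omega|^{-2}>1$. The trace of $(B_{i_1}/\omega)\cdots(B_{i_m}/\omega)$ is $1/z$, so distinct values of $z$ give non-similar pencils.

Put $x=|\omega|^2$ and $\vartheta=\sqrt{1-x}$. The pencil $(\mathbb G-\omega)/\vartheta$ is normalized, with $V=\vartheta^2I$, $\nu=m\vartheta^2$ and $\varphi=-m\log\vartheta^2-m\vartheta^2$. Restoring the factor $\vartheta$ gives the exponential rate $m(x-1)$.

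Consider two points $z,z'$, and let $\alpha=\bar\omega\omega'$ and $\mu=\vartheta\vartheta'$. The nonzero spectrum of $\cT$ is that of $B\mapsto\cS(MBM'^*)$ on block diagonal matrices. This is the map
\[
(Q_1,Q_2)\longmapsto\big(\Phi(\alpha Q_1+\mu Q_2),\ \Phi^*(\mu Q_1+\bar\alpha Q_2)\big),\qquad \Phi(E_{s+1,t+1})=\mathbf 1_{i_s=i_t}E_{s,t}.
\]
Here $\Phi$ is a partial shift on pairs $(s,t)$. It splits into one cycle, the diagonal $s=t$, and one path with $\ell$ edges for each repeat of length $\ell$. Isolated pairs contribute nothing.

On the cycle, $\Phi$ is unitary and its eigenvalues are the $m$-th roots of unity $\epsilon$. The cycle therefore contributes to $\det(1-\cT)$ the factor
\[
\prod_\epsilon\big(|1-\alpha\epsilon|^2-\mu^2\big)=\prod_\epsilon|\omega-\epsilon\omega'|^2=|z-z'|^2.
\]
When $z=z'$, the block $\epsilon=1$ has eigenvalues $1$ and $2x-1$. The contribution to $\det'$ is then $2\vartheta^2m^2x^{m-1}$, and $2\nu$ divided by this number is $1/(mx^{m-1})$.

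On a path, index the ranges of $\Phi$ and $\Phi^*$ by the edges, and let $W$ be the $\ell\times\ell$ shift. The contribution is
\[
\det\big((1-\alpha W)(1-\bar\alpha W^*)-\mu^2\big).
\]
This tridiagonal matrix has diagonal entries $x+x'$, except for one end entry $x+x'-xx'$. Opposite off-diagonal entries have product $xx'$. Its determinant thus satisfies
\[
\Lambda_\ell=(x+x')\Lambda_{\ell-1}-xx'\Lambda_{\ell-2},\qquad \Lambda_0=1,\quad \Lambda_1=x+x'-xx',
\]
and the solution is $\Lambda_\ell(x,x')$. Inserting these factors in Theorem \ref{thm:main} gives the formula.
\end{proof}

\paragraph{Examples.}
\begin{itemize}
\item For $w=G_1G_2$, expanding the determinant in minors gives exactly
\[
\E|\det(G_w-z)|^2=\frac{N!^2}{N^{2N}}\sum_{k\le N}\frac{(N|z|)^{2k}}{k!^2}\sim\sqrt{\pi N/|z|}\;e^{2N(|z|-1)}.
\]
This agrees with Theorem \ref{thm:words}.
\item The word $G_1^2G_2$ has $r_1=2$ and no other repeat. Its moment of order $2\gamma$ is asymptotically $(x(2-x))^{-\gamma^2}$ times that of $G_1G_2G_3$, where $x=|z|^{2/3}$.
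\end{itemize}

\subsection{Smallest singular values}

As $N\to\infty$, the points $Ns_k(G_1)$ converge to the hard edge Bessel process, in the singular value variable \cite{Fo}. Its first point exceeds $t$ with probability $e^{-t^2}$ \cite{Ed}.

\begin{theorem}\label{thm:edge}
The processes $\{N\nu_js_k(L_j)\}_{k\ge1}$, $1\le j\le p$, converge jointly to independent copies of this Bessel process.
\end{theorem}

\begin{proof}
Take $\gamma=0$, so that $\cD=1$. Apply Proposition \ref{prop:stein} to $f=\exp(-\sum_j\Tr h_j(D_j\hS_j^*\hS_j))$, where the $h_j\ge0$ are smooth with compact support in $[0,\infty)$. This shows that the processes $\{\sqrt{D_j}\,s_k(\hS_j)\}_k$ have the stated limit. Split \eqref{xi} at $b=\lfloor K^3\rfloor$, as in Lemma \ref{lem:convert}. For each fixed $k$ we get, in probability,
\[
\big(Ds_k(\hS)^2\big)^{-1}=(1+o(1))\,\sigma_k^{-2}+o(1).
\]
So the $\sigma_k=N\nu s_k(L)$ have the same limit.
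\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smin}]
Let $L=(\mathbb G-\omega)/\vartheta$. The first diagonal block of $L^{-1}$ is $\vartheta\omega^{m-1}(G_w-z)^{-1}$. By Proposition \ref{prop:null}, the first blocks of $v_1,\dots,v_b$ have Gram matrix $(1+o(1))I/m$, and the same holds for $u_1,\dots,u_b$. The terms with $k>b$ have norm $o(N)$, by Corollary \ref{cor:count}. The norm of this block is therefore $(1+o(1))/(ms_1(L))$ in probability. Since $\nu=m\vartheta^2$, we obtain
\[
N\vartheta|\omega|^{1-m}s_{\min}(G_w-z)=(1+o(1))\,N\nu s_1(L),
\]
and Theorem \ref{thm:edge} applies.
\end{proof}

\end{document}
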